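\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\B{\mathbb{B}}
\def\cA{\mathcal{A}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\DeclareMathOperator{\flux}{flux}
\DeclareMathOperator{\Sum}{Sum}

\begin{document}

\title{The Jones polynomial of cables and the wrapping number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The degree of the Kauffman bracket of a link in a solid torus is at most the wrapping number of the link. Hoste and Przytycki conjectured that this bound is attained, and proved it under an adequacy hypothesis.

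We prove that the bound is attained by infinitely many cables of every link. Hence the colored Jones polynomials determine the wrapping number. As an application, the satellite of an adequate knot $K$ with any fixed pattern of wrapping number $w$ has crossing number at least $(w^2-o(1))\,c(K)$ as $c(K)\to\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Roughly speaking, the wrapping number of a link in a solid torus counts the strands that cannot be pushed off a meridian disk. Unlike the winding number, it is not a homological quantity: it vanishes only when the link lies in a ball. The Kauffman bracket of such a link is a polynomial in the core of the solid torus, and its degree is at most the wrapping number. The \emph{wrapping conjecture} of Hoste and Przytycki \cite{HP} asserts that the two are equal.

This conjecture is one instance of a general difficulty. Dasbach, Futer, Kalfagianni, Lin and Stoltzfus \cite{DFKLS} expand the Kauffman bracket of any diagram over the subgraphs of a ribbon graph, and recover from this the classical bounds on its degree. The bounds are attained when the diagram is adequate, because then a single term dominates. For other diagrams the extreme terms may cancel, and it is hard to tell whether a cancellation has a topological cause.

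We show that a cancellation which persists in all high cables does have such a cause, namely an embedded disk. The main result, Theorem \ref{thm:main}, says that \emph{if a link has wrapping number $w$, then its $r$-cable has bracket of degree exactly $wr$ for infinitely many $r$}. There is no hypothesis on the link or on its diagram. It follows that the colored Jones polynomials, and hence the finite type invariants, determine the wrapping number about any unknotted component of a link. The case of wrapping number zero already implies that they detect the unknot. We do not decide the original case $r=1$.

The theorem also bounds crossing numbers. It is an old question whether a satellite has more crossings than its companion \cite[Problem 1.67]{Kirby}, and the expected ratio is at least $w^2$ \cite{HTW}. In general only the ratio $10^{-13}$ is known, by work of Lackenby \cite{La}. For adequate companions, sharp results are known for Whitehead doubles and for cables \cite{KL,KMc}. We obtain the ratio $w^2$ asymptotically for adequate companions and every pattern. We also show that repeated twisting along a disk raises the crossing number by at least $\lfloor w^2/2\rfloor$ per twist, asymptotically. For $w=2$ this proves a conjecture of Baker and Motegi \cite{BM}.

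Earlier work on the wrapping conjecture treats special families of links, either for the bracket \cite{HP} or for annular Khovanov homology \cite{Ma,DZ}. For arbitrary links, Xie and Zhang \cite{XZ} show that annular instanton homology computes a related minimum, in which meridional surfaces of all genera compete with disks.

Our proof never examines the cancellation directly. The top coefficient $a(r)$ of the $r$-cable satisfies a linear recursion in $r$, and $a(0)\neq0$. So $a(r)$ can vanish for all large $r$ only if the recursion cannot be solved backwards at some $r\geq0$. We show that this can only happen when a certain normal surface has large Euler characteristic. That surface turns out to be a disk which lowers the wrapping number.

Several ingredients are due to others. The recursions come from the theory of Sabbah \cite{Sa} and of Garoufalidis and L\^e \cite{GL1,GL2}. The correspondence between the factorials of the $R$-matrix and tetrahedra goes back to D.~Thurston \cite{Th}; we use the version in \cite{CM}. The idea that linear terms in exponents are Euler characteristics appears in \cite{KT,GHHR,Lee}. The argument of Section \ref{sec:recursion} borrows from Kouchnirenko's use of Koszul complexes \cite{Ko} and from the Morse theory of sheaves \cite{KS}.

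Section \ref{sec:tangles} reduces the problem to a statement about tangles. Section \ref{sec:sum} writes the top coefficient as a state sum, and Section \ref{sec:surfaces} relates this sum to normal surfaces. The recursion is constructed in Section \ref{sec:recursion} and the main theorem is deduced in Section \ref{sec:wrapping}. Section \ref{sec:crossing} contains the applications to crossing numbers.

\section{Cables and tangles}\label{sec:tangles}

The Kauffman bracket $\langle L\rangle$ of a framed link in the solid torus lies in $\Z[A^{\pm1}][z]$, where $z^j$ stands for $j$ parallel cores. Let $U_0=1$, $U_1=z$ and $U_{r+1}=zU_r-U_{r-1}$.

\begin{df}
The \emph{wrapping number} of $L$ is the least number of points in which $L$ meets a meridian disk transversely. The \emph{$r$-cable} of $L$ is obtained by decorating every component with $U_r$. Its bracket is written $\langle L\rangle_r$.
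\end{df}

If $L$ has wrapping number $w$, then $\deg_z\langle L\rangle_r\leq wr$. We will express the coefficient of $z^{wr}$ through a tangle.

Let $\B$ be the ball obtained from $D^2\times[-1,1]$ by collapsing the two end disks to points $\top$ and $\bot$. Diagrams are drawn in $D^2$, with overstrands nearer to $\top$. Let $V_r$ be the irreducible representation of $U_q(\mathfrak{sl}_2)$ of dimension $r+1$. Index a weight basis of $V_r$ by $x\in\{-r/2,\dots,r/2\}$.

\begin{df}
A \emph{signed tangle} is an oriented tangle $T\subset\B$, with $w\geq1$ ends entering at the bottom of the diagram and $w$ ends leaving at the top, together with signs $f(e)=\pm1$ on the ends whose sum is zero. Color $T$ by $V_r$. Its \emph{extreme coefficient} $a(r)$ is the entry of the Reshetikhin--Turaev operator with $x=f(e)r/2$ at each bottom end and $x=-f(e)r/2$ at each top end.
\end{df}

Changing the framing or rescaling the basis multiplies $a(r)$ by a nonzero factor. We will ignore such factors.

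\begin{df}
A \emph{ring} is a simple closed curve $\gamma\subset\partial\B$ that misses the ends and crosses each vertical arc from $\top$ to $\bot$ once. Its \emph{flux} is the sum of $f(e)$ over the ends on the same side of $\gamma$ as $\top$. An \emph{obstruction} is a properly embedded disk, bounded by a ring $\gamma$, that meets $T$ transversely in fewer than $\flux(\gamma)$ points.
\end{df}

\begin{example}
Let $T$ be one crossing, with $f=1$ on the ends of the overstrand and $f=-1$ on the others. A horizontal disk between the strands has flux $2$, so it is an obstruction. Formula \eqref{eq:R} below gives $a(r)=0$ for all $r>0$. With the opposite signs this disk has flux $-2$, and $a(r)$ never vanishes.
\end{example}

\begin{lem}\label{lem:cut}
Let $L$ have wrapping number $w\geq1$. There is a signed tangle without obstructions such that $a(r)\neq0$ if and only if $\deg_z\langle L\rangle_r=wr$.
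\end{lem}

\begin{proof}
Orient $L$ and cut along a meridian disk $D$ that meets it in $w$ points. We get a tangle in a ball whose boundary consists of two copies $D^-,D^+$ of $D$. We may assume that their common boundary $C$ consists of two vertical arcs. Put $f=1$ on $D^-$ and $f=-1$ on $D^+$.

The cabled tangle is an element of the Temperley--Lieb algebra on $wr$ strands. The coefficient of $z^{wr}$ in its closure is the coefficient of the identity diagram. This is also the scalar by which it acts on a vector of extreme weight in $V_1^{\otimes wr}$, since the other basis diagrams kill such a vector. By the usual identification of the two theories \cite{KM,Lic}, this scalar is, up to a unit, the entry of the $V_r$-colored operator between vectors of extreme weight.

The extreme weight space has dimension one. So braiding the ends inside $D^-$ or $D^+$ changes the entry by a nonzero factor. We may therefore arrange that the $w$ incoming ends are consecutive around the diagram. Bend these to the bottom and the others to the top. The duality maps pair weight vectors with weight vectors, so the entry is now a nonzero multiple of $a(r)$.

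Suppose that $E$ is an obstruction, meeting $T$ in $p$ points. Its boundary cuts each of $D^\pm$ along one arc. Let $n^\pm$ be the number of ends in the upper part of $D^\pm$, so that $p<n^--n^+$. The union of $E$, the lower part of $D^-$ and the upper part of $D^+$ is a disk bounded by $C$. It gives a meridian disk that meets $L$ in $p+(w-n^-)+n^+<w$ points, a contradiction.
\end{proof}

\section{From a tangle diagram to a state sum}\label{sec:sum}

Let $\F=\mathbb C(v)$ and $q=v^4$. Put $\{l\}=q^{l/2}-q^{-l/2}$ and $\{l\}!=\{1\}\cdots\{l\}$.

\subsection{The state sum}
By Alexander's argument, a signed tangle is obtained from a braid on more than $w$ strands by closing all but the first $w$ strands to the right. For each braid generator $g$, insert the trivial word $gg^{-1}g^{-1}g$. Then the diagram is connected, and every component has both overcrossings and undercrossings. Each region is a disk that meets $\partial D^2$ in at most one arc. We speak of \emph{boundary} and \emph{interior} regions. Let $R_*$ be the innermost region of the closure. The edges of the diagram will be called \emph{segments}.

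Label each segment by an integer $j\in[0,r]$, and put $x_j=j-r/2$. At a crossing of sign $\varepsilon$, the label of the overstrand changes from $o$ to $o'=o+m$, and that of the understrand from $u$ to $u'=u-m$, where $m\geq0$. The crossing contributes
\begin{equation}\label{eq:R}
\varepsilon^m\,q^{\varepsilon(x_ox_u+x_{o'}x_{u'})/2+\varepsilon m(m-1)/4}\,
\frac{\{o'\}!\,\{r-u'\}!}{\{o\}!\,\{r-u\}!\,\{m\}!}.
\end{equation}
Each closing arc contributes $q^{x}$, and $a(r)$ is the sum over all labelings. These are the formulas of \cite[\S2]{Mu}, read from bottom to top, after rescaling the $j$th basis vector by $\{j\}!\{r-j\}!$.

Write $x=y_{\rm right}-y_{\rm left}$ for numbers $y_R$ attached to the regions. On boundary regions $y_R=d_Rr/2$, where $d_R$ is zero on the leftmost region and increases by $f(e)$ as we pass the end $e$ counterclockwise. From now on, a \emph{state} is a pair $(y,r)$ with $r\in\Z$, with these boundary values, and with $x\in r/2+\Z$ on every segment. The states form a lattice.

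The \emph{$A$-corners} of a crossing are those joined by its $A$-splicing. They are the top and bottom corners if $\varepsilon=1$, and the side corners if $\varepsilon=-1$. The other two are \emph{$B$-corners}. We write $y_A,y_A',y_B,y_B'$ for the four values at a crossing. Let $\cT$ be an index set with five elements for each crossing: its four half-edges, and one \emph{central} index. Define
\[
\sigma_i(y)=\begin{cases}
y_A-y_B&\text{for a half-edge between these two corners,}\\
y_B+y_B'-y_A-y_A'&\text{for a central index.}
\end{cases}
\]
Let $t_i=1,-1,0$ for incoming, outgoing and central indices respectively, and set
\begin{equation}\label{eq:l}
l_i=\sigma_i(y)+t_i(r+1)/2-|t_i|/2 .
\end{equation}
In the notation of \eqref{eq:R}, the incoming $l_i$ are $o$ and $r-u$. The outgoing ones are $-1-o'$ and $-1-(r-u')$, and the central one is $m$. The vector $l$ determines the state. Indeed, it determines $r$ along a segment running from an overcrossing to an undercrossing, and then it determines every $x$.

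Define $g^+(l)=1/\{l\}!$ for $l\geq0$ and $g^+(l)=0$ for $l<0$. Define $g^-(l)=(-1)^l\{-l-1\}!$ for $l<0$. We can extend $g^-$ to $\Z$, with $g^-(0)=0$, so that for all $l$
\begin{equation}\label{eq:g}
\{l\}g^+(l)-g^+(l-1)=0,\qquad \{l\}g^-(l)-g^-(l-1)=g^+(l).
\end{equation}
Let $g_i=g^-$ for outgoing $i$, and $g_i=g^+$ otherwise. Finally, summing over crossings $c$, put
\[
Q(y)=\sum_c\frac{(y_B-y_B')^2-(y_A-y_A')^2}{4},\qquad
Q_1(y)=y_{R_*}-\sum_c\frac{\varepsilon_c\,\sigma_c(y)}4 .
\]
Expanding the exponent in \eqref{eq:R} gives, up to a nonzero factor,
\begin{equation}\label{eq:a}
a(r)=\sum_y\pm q^{Q(y)+Q_1(y)}\prod_{i\in\cT}g_i(l_i).
\end{equation}
The sign is $\prod_c\varepsilon_c^{l_c}\prod_{t_i=-1}(-1)^{l_i}$.

\begin{lem}\label{lem:finite}
For $r\geq0$, the sum \eqref{eq:a} may be taken over all states with this $r$. For any $r\in\Z$, only finitely many states satisfy given lower bounds on the incoming and central $l_i$.
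\end{lem}

\begin{proof}
Suppose that $r\geq0$ and that the incoming and central $l_i$ are nonnegative. Along a maximal run of overcrossings the labels start at $0$ or more and do not decrease. They end at $r$ or less, because the run stops at an undercrossing or at an end of $T$. The same holds, reversed, for runs of undercrossings. So all labels lie in $[0,r]$. For $r=0$, the same argument applied to real $y$ shows that the polyhedra in the second claim have trivial recession cone.
\end{proof}

We take \eqref{eq:a} as the definition of $a(r)$ for all $r\in\Z$. Note that $a(0)\neq0$.

\subsection{Difference operators}
Define a function $\Theta$ of $(l,r)\in\Z^{\cT}\times\Z$ as follows. It equals $\pm q^{Q(y)+Q_1(y)}$, as in \eqref{eq:a}, if $(l,r)$ comes from a state, and zero otherwise. Let $S_i$ and $S$ be the shifts $l_i\mapsto l_i+1$ and $r\mapsto r+1$. Let $Y_i$ and $Y$ be multiplication by $v^{l_i}$ and $v^r$. We write $X^u$ for a Laurent monomial in these operators, and $\cV$ for the span of all $X^u\Theta$.

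Two functions $X^u\Theta$ either have disjoint supports or differ by a multiple of a character. Hence $\cV$ has a basis of such functions, indexed by the group $\Gamma$ of exponents $u$ modulo those for which $X^u\Theta$ is proportional to $\Theta$.

Put $Z_i=q^{l_i/2}$ and consider the commuting operators
\[P_i=Z_i-Z_i^{-1}-S_i .\]
Let $\cO=\F[\delta_i]/(\delta_i^2)$, with one variable for each outgoing $i$, and set $\delta_i=0$ for the other indices. For $\theta\in\cV$ and a squarefree monomial $\delta$, define a function of $r$ by
\[\Sum(\theta\otimes\delta)=\sum_l\theta(l,r)\prod_ig_i(l_i),\]
where $g^-$ is replaced by $g^+$ for each $\delta_i$ dividing $\delta$. The sum is finite by Lemma \ref{lem:finite}. The map $\Sum$ commutes with $S$ and $Y$, and $\Sum(\Theta)=a$. By \eqref{eq:g}, it vanishes on the image of every $P_i-\delta_i$.

\subsection{Weights}
A \emph{weight} is a homomorphism $\varphi\colon\Gamma\to\R$ with $\varphi(Y)=0$. It is determined by
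\[\sigma_i=\varphi(q^{l_i}),\qquad\omega_i=\varphi(S_i),\qquad\lambda=\varphi(S).\]

\begin{lem}\label{lem:weights}
Such numbers define a weight if and only if $\sigma_i=\sigma_i(\eta)$ for some $\eta$ vanishing on the boundary regions, and the quantities
\[E_R=\sum_i\omega_i\frac{\partial\sigma_i}{\partial y_R}-\frac{\partial Q}{\partial y_R}(\eta)\]
satisfy
\begin{equation}\label{eq:weights}
E_R=0\ \text{ for interior }R,\qquad
2\lambda=-\sum_it_i\omega_i-\sum_{R\ {\rm boundary}}d_RE_R .
\end{equation}
There are weights with $\lambda=-1$.
\end{lem}

\begin{proof}
Up to finite index, the monomials that preserve the line of $\Theta$ are generated by two kinds. The first are the multiplications that are constant on the support of $\Theta$. These give the condition on $\sigma$. The second are the shifts along the support, each divided by the resulting change of $q^{Q}$. Shifting an interior $y_R$ gives $E_R=0$, and shifting $r$ gives the formula for $\lambda$. Since $l$ determines the state, the equations can be solved for $\omega$ when $\eta=0$ and $\lambda=-1$.
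\end{proof}

The three monomials of $P_i$ have weights $\sigma_i/2$, $-\sigma_i/2$ and $\omega_i$. Let $\mu_i(\varphi)\geq0$ be the largest of these. Sorting weights according to which monomials attain each $\mu_i$ divides the space of weights into relatively open rational \emph{cones}.

\begin{df}
A weight, or its cone, is \emph{normal} if every $\mu_i$ is attained at least twice.
\end{df}

For a normal weight, each index has $\sigma_i=\omega_i=0$, in which case we put $k_i=0$, or is of one of the following types, with $k_i>0$.
\[
\begin{array}{c|c|c|c|c}
\text{type}&\sigma_i&\omega_i&G_i&\text{leading part of }P_i\\\hline
+&k_i&k_i/2&S_iZ_i^{-1}&(1-G_i)Z_i\\
-&-k_i&k_i/2&(S_iZ_i)^{-1}&-(1+G_i^{-1})Z_i^{-1}\\
0&0&-k_i&Z_i^2&(G_i-1)Z_i^{-1}
\end{array}
\]
Call $i$ a \emph{saddle} if it is a half-edge of type $0$, or a central index whose type is the sign of its crossing. Define $\rho(\varphi)$ by
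\begin{equation}\label{eq:rho}
2\rho(\varphi)=2\eta_{R_*}-\sum_it_i\omega_i-\sum_{\rm saddles}k_i .
\end{equation}
The function $\rho$ is linear on the closure of each normal cone.

\begin{lem}\label{lem:gauss}
Let $\varphi$ be a normal weight with $\eta$, $\lambda$ and all $k_i$ integral, and let $G=q^{-\lambda r}\prod_iG_i^{k_i}$. Then $G$ multiplies $X^u\Theta$ by $\pm q^{\rho(\varphi)+\varphi(u)}$, with a sign independent of $u$.
\end{lem}

\begin{proof}
In all three cases, a direct calculation gives
\[(G_i^{k_i}\theta)(l_i)=q^{-\omega_i(l_i+1/2+\sigma_i/2)-k_i^0/2}\,\theta(l_i+\sigma_i),\]
where $k_i^0=k_i$ for type $0$, and $k_i^0=0$ otherwise. It follows that $GX^u=q^{\varphi(u)}X^uG$, so it suffices to treat $\Theta$.

Put $\bar y=y+\eta/2$. By \eqref{eq:l}, the value of $G\Theta/\Theta$ at the state $(y,r)$ is $\pm q$ to the power
\[
-\lambda r-\sum_RE_R\,\bar y_R-\frac{r+1}2\sum_it_i\omega_i
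-\frac12\sum_{c}\omega_c-\frac12\sum_ik_i^0+Q_1(\eta).
\]
By \eqref{eq:weights}, the terms involving $y$ and $r$ cancel. At a central index, the quantity $-\omega_c/2-k_c^0/2-\varepsilon_c\sigma_c/4$ equals $-k_c/2$ for a saddle and zero otherwise. What remains is $\rho(\varphi)$.
\end{proof}

\section{Normal surfaces}\label{sec:surfaces}

Cut $\B$ into vertical pieces lying over the crossings, segments and regions of the diagram. A cross-section of the piece over a segment is a bigon with vertices $\top,\bot$, punctured once by $T$. Its two sides are the \emph{edges} of the adjacent regions. Divide it into two triangles by \emph{radial edges} from the puncture to $\top$ and $\bot$.

The piece over a crossing, which we call a \emph{block}, is a twice-punctured bigon times an interval. Five flips carry the triangulation on its incoming side to the one on its outgoing side.
\begin{enumerate}
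\item At the incoming overstrand, flip the radial edge to $\bot$. It becomes a loop at $\top$ around the puncture. At the incoming understrand, flip the radial edge to $\top$, obtaining a loop at $\bot$.
\item The edge of the bottom region is now a diagonal of the quadrilateral formed by the two loops and the edges of the two side regions. Flip it to the edge of the top region. The punctures have changed sides.
\item Flip the two loops back to radial edges.
\end{enumerate}
Each flip is realized by a tetrahedron, and these tetrahedra are indexed by $\cT$.

\begin{df}
A \emph{patched surface} is a choice of a compact normal surface in each block, subject to two conditions. Over a segment joining two crossings, the two systems of normal curves agree except for the number of circles around the puncture. At an end of $T$, the curves meet the two sides of the bigon equally often.
\end{df}

The edge of a region $R$ is then met a well-defined number $W_R$ of times, and $W_R$ has a common value $W$ on the boundary regions. Adding product pieces over the segments, and $W_R$ horizontal copies of each region, gives an embedded surface $F\subset\B\smallsetminus T$. Every component of $F$ is again a patched surface.

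In a bigon at an end of $T$, every arc runs from one side to the other: arcs returning to the left side and arcs returning to the right side are equally numerous, and cannot coexist. So $\partial F$ consists of $W$ rings and some circles around $T$, namely the unmatched ones and those at the ends. Let $p_+$ of these circles belong to outgoing half-edges and $p_-$ to incoming ones. Capping them with disks gives a properly embedded surface $\widehat F\subset\B$ that meets $T$ in $p_++p_-$ points.

At a half-edge, let $c^\top,c^\bot$ be the numbers of points of $F$ on the radial edges, and put $h=(c^\bot-c^\top)/2$. Let $\ell^\top,\ell^\bot$ be the numbers of points on the two loops of a block. Set $\eta_R=(W_R-W)/2$, $\sigma_i=\sigma_i(\eta)$, and
\begin{equation}\label{eq:omega}
\omega_i=\begin{cases}
\ell^\top/2+h-(W_A+W_B)/4&\text{on the overstrand,}\\
\ell^\bot/2-h-(W_A+W_B)/4&\text{on the understrand,}\\
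(\ell^\top+\ell^\bot)/2-(W_A+W_A'+W_B+W_B')/4&\text{if $i$ is central.}
\end{cases}
\end{equation}
In the tetrahedron $i$, count the points of $F$ on each pair of opposite edges. The three totals are $\sigma_i$, $-\sigma_i$ and $2\omega_i$, up to a common constant. For a normal surface the largest total occurs twice, and half its excess over the third is the number of quadrilaterals. So the tetrahedron contains $k_i$ quadrilaterals. They miss the flipped edge exactly when $i$ is a saddle.

\begin{lem}\label{lem:dictionary}
These numbers define a normal weight $\varphi_F$, which is additive under disjoint union. Every rational normal weight has a positive multiple of the form $\varphi_F$.
\end{lem}

\begin{proof}
Consider a corner of the crossing $c$ in the region $R$, opposite to the region $R'$. Let it lie between the half-edges $i$ and $j$, with $j$ following $i$ counterclockwise. Its contribution to $E_R$ is
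\[\pm\big(\omega_i+\omega_j-\omega_c+(\eta_R-\eta_{R'})/2\big),\]
with the plus sign at an $A$-corner. The half-edge $i$ is on the overstrand exactly at $A$-corners. So by \eqref{eq:omega}, the contribution is $h_i-h_j$. Circles around the puncture do not affect $h$, so $h$ has one value on each segment, and the sum telescopes. Thus $E_R=0$ for interior $R$. If $R$ lies between the ends $e$ and $e'$, in counterclockwise order, then
\begin{equation}\label{eq:ER}
E_R=h(e)-h(e').
\end{equation}
Define $\lambda$ by \eqref{eq:weights}. This gives a normal weight, and additivity is clear.

Conversely, let $\varphi$ be a rational normal weight, and put $W_R=2\eta_R+W$. At each crossing, solve the five equations \eqref{eq:omega} for $\ell^\top,\ell^\bot$ and the four values of $h$. There is one free parameter, which adds a constant to these four values. The equations $E_R=0$ allow us to choose the parameters so that $h$ agrees at the two ends of every segment. Increasing $W$ increases $\ell^\top$ and $\ell^\bot$ by the same amount.

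In each block, the two half-edges of a strand share one radial edge. Give both shared edges the number $K$. The remaining radial edges are then determined by $h$. After scaling $\varphi$ we may take all the numbers to be even integers. If $W$ is large and $K$ is much larger, they satisfy the triangle inequalities in every face. Since $\varphi$ is normal, the largest of the three totals occurs twice in each tetrahedron. So the numbers are realized by a normal surface in each block, and these form a patched surface.
\end{proof}

\begin{lem}\label{lem:euler}
For the weight $\varphi_F$ we have
\[2\rho=\chi(\widehat F)-W-2p_-,\qquad
2\lambda=p_+-p_--\sum_{\gamma\subset\partial\widehat F}\flux(\gamma).\]
\end{lem}

\begin{proof}
A normal disk meets the two incoming faces of its tetrahedron in one arc, unless it is a quadrilateral missing the flipped edge, when it meets them in two. So the part of $F$ in a block has Euler characteristic $(W_{\rm left}+W_{\rm right})/2$ minus the sum of $k_i$ over the saddles of the block. Here left and right refer to the side corners. Gluing across a segment subtracts half the sum of the two adjacent $W_R$. Filling in an interior region adds $W_R$.

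Let $n_R$ be the number of top and bottom corners in $R$. The total coefficient of $W_R$ is then $1-n_R/2$ for an interior region, and $(1-n_R)/2$ for a boundary region. For interior regions $n_R=2$, except that $n_{R_*}=0$. For boundary regions $n_R=1$, except that $n_R=0$ on the far left and $n_R=2$ on the far right. Hence
\begin{equation}\label{eq:chi}
\chi(F)=W_{R_*}-\sum_{\rm saddles}k_i .
\end{equation}

At each half-edge put $\kappa=(c^\top+c^\bot)/2-(W_A+W_B)/4$. By \eqref{eq:omega}, a strand passing through a crossing has $\omega_{\rm out}-\omega_{\rm in}=\kappa_{\rm out}-\kappa_{\rm in}$. A circle around the puncture adds one to $\kappa$, and at an end of $T$ the number of such circles is exactly $\kappa$. Regrouping the sum by segments, we find
\[-\sum_it_i\omega_i=p_+-p_-.\]
Together with \eqref{eq:rho}, \eqref{eq:chi} and $\chi(\widehat F)=\chi(F)+p_++p_-$, this gives the first formula.

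By \eqref{eq:ER}, we have $\sum d_RE_R=\sum_ef(e)h(e)$. A ring contributes $1/2$ to $h(e)$ if $e$ lies above it, and $-1/2$ otherwise. As $\sum f(e)=0$, it contributes its flux to the sum. The second formula now follows from \eqref{eq:weights}.
\end{proof}

\begin{cor}\label{cor:negative}
Suppose that $T$ has no obstruction. If $\varphi$ lies in a one-dimensional normal cone and $\lambda<0$, then $\rho(\varphi)<0$.
\end{cor}

\begin{proof}
After scaling, $\varphi=\varphi_F$. Some component of $F$ contains a quadrilateral, since $\varphi\neq0$. The weight of this component is nonzero and lies in the closure of the cone of $\varphi$, so it is a positive multiple of $\varphi$. We may thus assume that $F$ is connected.

Suppose that $\rho\geq0$, and apply Lemma \ref{lem:euler}. If $W=0$, then $\lambda<0$ gives $p_->p_+$, while $\chi(\widehat F)\geq2p_-$. So $\widehat F$ is a sphere meeting $T$ exactly once, which is impossible. If $W\geq1$, then $\chi(\widehat F)\leq1$. So $\widehat F$ is a disk, $W=1$ and $p_-=0$. Now $\lambda<0$ says that $p_+<\flux(\partial\widehat F)$, and $\widehat F$ is an obstruction.
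\end{proof}

\section{The recursion}\label{sec:recursion}

Let $\cA$ be the algebra generated by $Y^{\pm1}$ and $S$, acting on functions $\Z\to\F$. It is a skew polynomial ring over $\F[Y^{\pm1}]$, so it is Noetherian. Our goal is to show that $p(Y)a\in S\cA a$ for a polynomial $p$ with no zeros at $Y=v^r$, $r\geq0$.

\subsection{Holonomic functions}
The \emph{quantum torus} in $n$ variables is generated by the $n$ shifts, the multiplications by $v^{u_1},\dots,v^{u_n}$, and their inverses. For an element of a module over it, consider the dimension of the span of its images under monomials of degree at most $N$. A function $\Z^n\to\F$ is \emph{holonomic} if this dimension is $O(N^n)$. We use two facts; see \cite{Sa} and \cite[\S\S3, 5]{GL2}.
\begin{itemize}
\item For a nonzero element of any module, the dimension is at least a positive constant times $N^n$. This holds over $\mathbf k(v)$ for any field $\mathbf k$ of characteristic zero.
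\item A function of one variable is holonomic if it satisfies a nonzero linear recursion with coefficients polynomial in $v^u$. Products and integral affine substitutions preserve holonomicity. So does summation over a variable in which the support is finite.
\end{itemize}
It follows from \eqref{eq:g} and Lemma \ref{lem:finite} that $\Sum(X^u\Theta\otimes\delta)(r)$ is holonomic in $(u,r)$, as $X^u$ ranges over the monomials in the $S_i$ and $Y_i$.

\begin{lem}\label{lem:growth}
Let $\Phi(u,r)$ be holonomic on $\Z^n\times\Z$. There are an integer $C$ and a finitely generated $\cA$-module $\Lambda$ of functions of $r$ such that $\Phi(u,\cdot)\in S^{-C(1+|u|)}\Lambda$ for all $u$.
\end{lem}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $s$ be the shift of $u_1$ in either direction, and let $y=v^{u_1}$. Let $\mathcal B$ be generated by $y^{\pm1}$ and the quantum torus in the other $n$ variables. Put $M_j=\sum_{i\geq j}s^i\mathcal B\Phi$.

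We claim that $p(y)\Phi\in M_1$ for some polynomial $p\neq0$. Otherwise $\Phi$ is nonzero in $\F(y)\otimes_{\F[y^{\pm1}]}(M_0/M_1)$. By the first fact, there are at least a constant times $N^n$ monomials $X$ in the other variables, of degree at most $N$, whose images $X\Phi$ are independent there over $\F(y)$. The functions $s^iy^jX\Phi$ with $0\leq i,j\leq N$ are then independent over $\F$, as one sees by looking at the least $i$ in a relation. There are on the order of $N^{n+2}$ of them, which contradicts holonomicity.

Since $p(v^{u_1})\neq0$ for large $|u_1|$, the claim lets us reduce $|u_1|$ step by step. Each step shifts the other variables by a bounded amount. So $\Phi(u,\cdot)$ is an $\F[Y^{\pm1}]$-linear combination of functions $S^j\Phi(u',\cdot)$, with $u_1'$ bounded and with $|j|$ and $|u'|$ of size $O(1+|u|)$. Apply the inductive hypothesis to these finitely many restrictions of $\Phi$.
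\end{proof}

\subsection{The Koszul complex}
Let $\cK$ be the Koszul complex of the commuting operators $P_i-\delta_i$ on $\cV\otimes\cO$. Its \emph{generators} are the triples $\xi=(I,u,\delta)$, where $I\subset\cT$, $u\in\Gamma$, and $\delta$ is a squarefree monomial. Such a generator has degree $-|I|$. The map $\Sum$ is defined on $H^0(\cK)$.

Let $\cX$ be the affine space of weights with $\lambda=-1$. The \emph{level} of $\xi$ is the convex function on $\cX$ given by
\[\varphi\longmapsto\varphi(u)+\sum_{i\in I}\mu_i(\varphi).\]
The differential does not increase levels. The operator $Y$ preserves levels and commutes with the differential.

Fix an integer $r_0\geq0$. Call an $\F[Y^{\pm1}]$-module \emph{negligible} if each element is killed by a polynomial that does not vanish at $Y=v^{r_0}$. This property passes to subquotients, extensions and direct limits.

Let $\tau\subset\cX$ be a relatively open rational polytope contained in one cone. All levels are affine on $\tau$. For an affine function $c$ on $\tau$, let $\cK^\tau_c$ be spanned by the generators of level $c$, with the part of the differential that preserves the level on $\tau$.

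\begin{lem}\label{lem:graded}
The cohomology of $\cK^\tau_c$ is negligible unless $\tau$ lies in a normal cone and $c=r_0-\rho$ on $\tau$.
\end{lem}

\begin{proof}
Filtering by the degree in the $\delta_i$, we may set $\delta_i=0$. The differential is then given by the leading parts of the $P_i$. If one of these is a monomial, the complex is acyclic. So suppose that the cone is normal.

Let $\cV_c\subset\cV$ be spanned by the basis elements of level $c$. Absorb the monomial factors shown in the table of Section \ref{sec:sum} into the generators. Then $\cK^\tau_c$ becomes the Koszul complex on $\cV_c$ of the operators $1\pm G_i^{\pm1}$, for $k_i>0$, and $P_i$, for $k_i=0$. These operators annihilate the cohomology, so each $G_i$ with $k_i>0$ acts on it as $\pm1$.

Take a rational point $\varphi\in\tau$, and a positive integer $N$ such that Lemma \ref{lem:gauss} applies to $N\varphi$. The corresponding operator $G$ acts on cohomology as $\pm q^{Nr}=\pm Y^{4N}$. It is also the scalar $\pm q^{N(\rho(\varphi)+c(\varphi))}$. So the cohomology is negligible unless $r_0=\rho(\varphi)+c(\varphi)$.
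\end{proof}

To combine the information from different cones we use sheaves; see \cite[Ch.~II]{KS} for the standard properties of their cohomology. Let $\Omega\subset\cX$ be a compact convex polytope and $s\in\R$. Inside the constant complex of sheaves $\cK$ on $\Omega$, let $\cK_s$ be the subcomplex whose stalk at $\varphi$ is spanned by the generators of level less than $s$ at $\varphi$. Each term of $\cK_s$ is a direct sum of constant sheaves on open convex sets, extended by zero. Cohomology with compact supports commutes with these sums.

Write $H(\Omega,s)$ for the hypercohomology of $\cK_s$ in degree zero. For $s'<s$ there are $\F[Y^{\pm1}]$-linear maps
\[H(\Omega,s')\longrightarrow H(\Omega,s)\longrightarrow H^0(\cK),\]
compatible with restriction to smaller polytopes.

\begin{lem}\label{lem:deep}
There is a constant $C(\Omega)$ with the following property. Every class in the image of $H(\Omega,s)\to H^0(\cK)$ is represented by a combination of generators whose level is less than $s+C(\Omega)$ on all of $\Omega$.
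\end{lem}

\begin{proof}
Let $C_0$ bound the absolute weights on $\Omega$ of all monomials in the $P_i$. Replace the level by the affine function $\varphi(u)+C_0|I|$, which the differential also does not increase. This defines complexes $\cK'_s$ with $\cK_s\subset\cK'_{s+C}$, where $C=C_0|\cT|$.

A generator appears in $\cK'_{s+C}$ over an open set $\Omega'$ whose complement is compact and convex. Its sheaf has cohomology $H^*(\Omega,\Omega\smallsetminus\Omega')$, which vanishes unless $\Omega'=\Omega$. So the constant subcomplex spanned by the generators that appear everywhere has the same hypercohomology as $\cK'_{s+C}$. In degree zero the two notions of level agree.
\end{proof}

Put $\|\varphi\|=\sum_i(3\mu_i-\omega_i)$. This function is convex, linear on each cone, and positive on nonzero weights. So $\Omega_N=\{\varphi\in\cX:\|\varphi\|\leq N\}$ is a compact polytope.

\begin{lem}\label{lem:morse}
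Suppose that $T$ has no obstruction, and let $s'<0$. For every large integer $N$ there is an $s>0$ such that $H(\Omega_N,s')\to H(\Omega_N,s)$ has negligible cokernel.
\end{lem}

\begin{proof}
Divide $\Omega_N$ into relatively open polytopes $\tau$ by intersecting its interior and its boundary with the cones. For large $N$, the vertices of this subdivision are of two kinds. An interior vertex lies in a one-dimensional cone. A boundary vertex lies on one of finitely many rays that start at interior vertices.

At a normal interior vertex, $\rho<0$ by Corollary \ref{cor:negative}. Along a normal ray $\rho$ is affine, so it either stays negative or tends to $+\infty$. Hence for large $N$, the value of $r_0-\rho$ at each normal vertex is either positive or less than $s'$. Choose $s>0$ so that none of these values lies in $[s',s)$.

We show that $\cK_s/\cK_{s'}$ has negligible hypercohomology. By the long exact sequences of the subdivision, it suffices to treat cohomology with compact supports on each $\tau$. A nonempty open convex subset of $\tau$ has such cohomology only in degree $\dim\tau$. There it is one-dimensional, and inclusions induce isomorphisms. So, up to a shift in degree, we must compute the cohomology of the subquotient of $\cK$ spanned by the generators whose minimum level on $\bar\tau$ lies in $[s',s)$.

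Filter this complex by the sum of the levels at the vertices of $\bar\tau$. These sums form a discrete set that is bounded below. The graded pieces are direct sums of complexes $\cK^\tau_c$ with $\min_{\bar\tau}c\in[s',s)$. If one of them had cohomology that is not negligible, then by Lemma \ref{lem:graded} this minimum would be the value of $r_0-\rho$ at a normal vertex. That contradicts the choice of $s$.
\end{proof}

\subsection{Solving backwards}

\begin{thm}\label{thm:recursion}
Let $T$ be a signed tangle without obstructions. Then its extreme coefficient satisfies a recursion
\[p_0(v^r)\,a(r)=\sum_{j=1}^dp_j(v^r)\,a(r+j),\qquad p_j\in\F[Y^{\pm1}],\]
in which $p_0(v^r)\neq0$ for every integer $r\geq0$. In particular, $a(r)$ does not vanish at $d$ consecutive nonnegative integers.
\end{thm}

\begin{proof}
The polynomials $p$ with $p(Y)a\in S\cA a$ form a principal ideal of $\F[Y^{\pm1}]$. It suffices to show, for each $r_0\geq0$, that this ideal contains a polynomial with $p(v^{r_0})\neq0$.

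Choose monomials $X^{u_1},\dots,X^{u_n}$ in the $S_i$ and $Y_i$ that give a basis of $\Gamma/\langle S,Y\rangle$ modulo torsion. The values $\varphi(u_k)$ are affine coordinates on $\cX$. Up to a scalar, every generator of degree zero has the form
\[\xi=S^jY^{j'}X^{u_0+\sum m_ku_k}\,\Theta\otimes\delta,\]
where $u_0$ ranges over a fixed finite set. Put $|m|=\sum|m_k|$. By Lemma \ref{lem:growth}, there are an integer $C_1>0$ and a finitely generated $\cA$-module $\Lambda$ such that, for all these generators,
\[\Sum(\xi)\in S^{\,j-C_1(1+|m|)}\Lambda .\]
Let $\mathcal M=\bigcup_jS^{-j}\cA a$. Since $\cA$ is Noetherian, $\Lambda\cap\mathcal M\subset S^{-j_0}\cA a$ for some $j_0$. As $S\mathcal M=\mathcal M$, this gives
\begin{equation}\label{eq:AR}
S^{j_0+1}\Lambda\cap\mathcal M\subset S\cA a .
\end{equation}

Let $\Omega$ be the cube $|\varphi(u_k)|\leq C_1$. The maximum level of $\xi$ on $\Omega$ is at least $-j+C_1|m|-C_2$, for a constant $C_2$. So if this maximum is sufficiently negative, then $\Sum(\xi)\in S^{j_0+1}\Lambda$. By Lemma \ref{lem:deep}, we can fix $s'<0$ such that $\Sum$ carries the image of $H(\Omega,s')$ into $S^{j_0+1}\Lambda$.

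Now take $N$ and $s>0$ as in Lemma \ref{lem:morse}, with $\Omega_N\supset\Omega$. The generator $\Theta$ has level zero everywhere, so it defines a class in $H(\Omega_N,s)$. By that lemma, $p(Y)\Theta$ comes from $H(\Omega_N,s')$ for some $p$ with $p(v^{r_0})\neq0$. Restricting to $\Omega$ and applying $\Sum$, we get $p(Y)a\in S^{j_0+1}\Lambda$. By \eqref{eq:AR}, $p(Y)a\in S\cA a$, as required.

Finally, if $a$ vanished at $d$ consecutive nonnegative integers, then solving the recursion backwards would give $a(0)=0$.
\end{proof}

\section{The wrapping number}\label{sec:wrapping}

\begin{thm}\label{thm:main}
Let $L$ be a link in a solid torus with wrapping number $w$. There is an integer $d$ such that, among any $d$ consecutive nonnegative integers, some $r$ satisfies
\[\deg_z\langle L\rangle_r=wr .\]
If $L$ is a knot and $w\geq1$, the link formed by $r$ parallel copies of $L$ satisfies the wrapping conjecture for these $r$.
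\end{thm}

\begin{proof}
For $w\geq1$, combine Lemma \ref{lem:cut} with Theorem \ref{thm:recursion}. For $w=0$, the bracket $\langle L\rangle_r$ is a constant, which is nonzero because its value at $A=-1$ is $\pm$ a power of $r+1$.

For a knot, $z^r-U_r$ is a combination of $U_j$ with $j<r$, and these cables have degree less than $wr$. So the parallel has degree $wr$. Its wrapping number is at least this degree and at most $wr$.
\end{proof}

Let $J_K(n)$ be the colored Jones polynomial in the variable $t=A^{-4}$. We use the zero framing, and normalize so that the unknot has the value $[n]=(t^{n/2}-t^{-n/2})/(t^{1/2}-t^{-1/2})$. Let $L(K)$ be the untwisted satellite with pattern $L$ and companion $K$. With every component of the pattern colored by $r+1$, we have \cite{MS}
\begin{equation}\label{eq:satellite}
J_{L(K)}(r+1)=\sum_{j=0}^{wr}c_j\,J_K(j+1).
\end{equation}
Up to units, the $c_j$ are the coefficients of $\langle L\rangle_r$ in the basis $U_j$. A formula of the same shape holds when the components have different colors.

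\begin{cor}\label{cor:detect}
Let $O$ be an unknotted component of a link $L\cup O\subset S^3$. The wrapping number of $L$ in the complement of $O$ is determined by the colored Jones polynomials of $L\cup O$. Hence it is also determined by the finite type invariants of $L\cup O$.
\end{cor}

\begin{proof}
Color $L$ by $r+1$ and $O$ by $n$. The invariant is $\sum_jc_j\,[(j+1)n]$. The functions $n\mapsto[(j+1)n]$ are linearly independent, so the invariants determine the $c_j$. By Theorem \ref{thm:main}, the wrapping number is the maximum of $\deg_z\langle L\rangle_r/r$ over $r\geq1$. After the substitution $t=e^h$, the Taylor coefficients of the colored Jones polynomials are invariants of finite type \cite{BL}.
\end{proof}

\begin{cor}\label{cor:unknot}
A knot with the colored Jones polynomials of the unknot is trivial.
\end{cor}

\begin{proof}
By the satellite formula, the Bing double of such a knot $K$ has the colored Jones polynomials of the two-component unlink. Its components are unknotted, so it is split by Corollary \ref{cor:detect}. If $K$ were nontrivial, the exterior of the Bing double would be the union of the exteriors of $K$ and of the Borromean rings along an incompressible torus. It would then be irreducible.
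\end{proof}

\begin{remark}
A preprint of Carmi and Cohen \cite{CC} claims that the Jones polynomial alone detects the unknot, which would imply Corollary \ref{cor:unknot}. We have not verified that claim and make no use of it.
\end{remark}

\section{Crossing numbers of satellites and twist families}\label{sec:crossing}

Let $\deg_+$ and $\deg_-$ be the highest and lowest degrees in $t$. Consider a diagram of a knot $K$ with $c_+$ positive and $c_-$ negative crossings, and put $c=c_++c_-$. Let $v_A$ and $v_B$ be the numbers of vertices of its all-$A$ and all-$B$ ribbon graphs. Applying \cite[Lemma 7.1]{DFKLS} to the parallels of the diagram gives
\begin{equation}\label{eq:degrees}
\begin{aligned}
2\deg_+J_K(r+1)&\leq c_+r^2+(c_+-c_-+v_B)\,r,\\
-2\deg_-J_K(r+1)&\leq c_-r^2+(c_--c_++v_A)\,r .
\end{aligned}
\end{equation}
If the diagram is adequate, both are equalities and $c$ is the crossing number $c(K)$; see \cite{Lic,KL}. In any case $v_A+v_B\leq c+2$.

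\begin{cor}\label{cor:satellite}
Let $P$ be any knot in the solid torus, with wrapping number $w\geq1$. As $K$ ranges over adequate knots with $c(K)\to\infty$,
\[\liminf\frac{c(P(K))}{c(K)}\geq w^2 .\]
If $K$ ranges over knots with adequate diagrams of writhe zero, the ratio tends to $w^2$.
\end{cor}

\begin{proof}
Fix $r\geq1$ such that $c_{wr}\neq0$ in \eqref{eq:satellite}. Let $C$ bound the absolute values of $\deg_\pm c_j$ for the nonzero $c_j$. Take an adequate diagram of $K$ with $c>4C$ crossings, and a minimal diagram of $P(K)$ with $c'=c'_++c'_-$ crossings. We claim that
\begin{equation}\label{eq:half}
c'_+r^2+(2c'+1)r\ \geq\ c_+w^2r^2-2cwr-2C .
\end{equation}
If $c_+wr<2c$, the right side is negative. Otherwise, by the equality case of \eqref{eq:degrees}, the degree $\deg_+J_K(wr+1)$ exceeds $\deg_+J_K(j+1)$ by at least $(c_+wr-c)/2\geq c/2>2C$ for every $j<wr$. So the last term of \eqref{eq:satellite} dominates, and
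\[2\deg_+J_{P(K)}(r+1)\geq c_+w^2r^2-cwr-2C .\]
Applying \eqref{eq:degrees} to $P(K)$ proves the claim.

Add \eqref{eq:half} to the same inequality for the negative crossings. We get
\[c'(r^2+4r)+2r\geq c\,(w^2r^2-4wr)-4C .\]
Thus the lower limit is at least $(w^2r-4w)/(r+4)$. By Theorem \ref{thm:main}, $r$ can be arbitrarily large.

When the writhe is zero, the usual diagram of $P(K)$ has $w^2c$ crossings plus a number that depends only on $P$.
\end{proof}

Let $K$ be a knot in the complement of an unknot $O$, with wrapping number $w$. Let $K_N$ be the result of $N$ full twists along $O$. The obvious diagrams give $c(K_N)\leq w(w-1)N+O(1)$. Baker and Motegi \cite{BM} conjecture that $c(K_N)/N$ tends to $w(w-1)$. They prove this when the winding number equals $w$, and for $w=2$ under an additional hypothesis.

\begin{cor}\label{cor:twist}
For every twist family,
\[\liminf_{N\to\infty}\frac{c(K_N)}{N}\geq\lfloor w^2/2\rfloor .\]
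In particular, if $w=2$ then $c(K_N)/N$ tends to $2$.
\end{cor}

\begin{proof}
We may assume that $w\geq2$. Fix $r\geq1$ with $c_{wr}\neq0$, and let $j_1$ be the least index with $c_{j_1}\neq0$. Up to a unit,
\[J_{K_N}(r+1)=\sum_jc_j\,t^{\pm N(j^2+2j)/4}\,[j+1].\]
For large $N$ the span of this polynomial is at least $N(w^2r^2-j_1^2)/4-O(1)$. By \eqref{eq:degrees}, the span is at most $(c(K_N)(r^2+r)+2r)/2$. Hence
\[\liminf\frac{c(K_N)}N\geq\frac{w^2r^2-j_1^2}{2(r^2+r)} .\]

To bound $j_1$, let $\nu$ be the absolute value of the winding number, and put $\chi_j(X)=X^j+X^{j-2}+\dots+X^{-j}$. At $t=1$ the invariant is a classical character: $\sum_jc_j\chi_j(X)=\chi_r(X^\nu)$. If $\nu=1$, this gives $j_1\leq r$, and $w$ is odd. If $\nu\neq1$, let $j\leq\nu$ be the least nonnegative exponent in $\chi_r(X^\nu)$. Then $X^{j+2}$ does not occur, so $c_j\neq0$ and $j_1\leq\nu$. Now let $r$ tend to infinity through the values given by Theorem \ref{thm:main}.
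\end{proof}

\begin{remark}
Both corollaries are asymptotic. The proof of Corollary \ref{cor:satellite} shows that, for each pattern with $w\geq2$, all but finitely many adequate knots satisfy $c(P(K))>c(K)$. It does not give $c(P(K))\geq w^2c(K)$ for every adequate $K$, because the terms of \eqref{eq:satellite} may cancel when the companion is small compared with the pattern.
\end{remark}

\end{document}
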